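# Zero-temperature equation of state of a two-dimensional Bose fluid with finite-range interaction to all loop orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero-temperature pressure of a two-dimensional Bose fluid with finite-range interaction has, in the thermodynamic limit, an asymptotic expansion to all orders in the interaction strength. The ratio of the range to the healing length is arbitrary. The potential is smooth and has a nonnegative Fourier transform; it may be anisotropic and have a dipolar tail. We calculate the first term beyond the Gaussian approximation and determine how far the known gradient-expansion formula is exact. The proof uses a density parametrization of the ground state and needs no regularization.

## 1. Introduction

The theory of weakly interacting bosons starts from Bogoliubov's treatment of small fluctuations around a uniform condensate [1]. In two dimensions, the leading equation of state was found by Schick [2] and its first correction by Popov [3]. Mora and Castin obtained the next universal term [4], which Pastukhov recovered in the hydrodynamic approach [5]. Finite-range effects were calculated at the Gaussian level by Salasnich [6], Beane [7] and Tononi [8], who truncate the gradient expansion of the potential and regularize the resulting divergence. Three-body effects have recently been analyzed by Liang, Yu and Tan [9]. The method of collective variables [10–12] gives formal higher corrections for a general potential, without a bound on the remainder.

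Results with controlled errors are more limited. For the dilute planar gas, Lieb and Yngvason proved Schick's formula [13], and Fournais, Girardot, Junge, Morin and Olivieri proved the Bogoliubov correction [14]. These terms depend only on the scattering length. When many particles lie within the range of the potential, Seiringer justified Bogoliubov theory in a fixed volume [15], and Boßmann, Petrat and Seiringer obtained an expansion to all orders for confined systems [16]. Dereziński and Napiórkowski treated the Bogoliubov order in volumes that do not grow too fast with the density [17]. These three works do not allow the thermodynamic limit to be taken first. In three dimensions, Giuliani and Seiringer reached the Bogoliubov order in that limit for a weakly coupled dense gas [18].

Here we take the thermodynamic limit first and then expand in the interaction strength, keeping the full momentum dependence of the potential. Our main result, Eq. (16), is that the loop expansion of the pressure is asymptotic to every order. Its first three terms are given in Eq. (20). We know of no earlier proof of any term beyond the Gaussian one in this regime.

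## 2. Loop expansion of the zero-temperature equation of state

### 2.1. Density parametrization of the ground state

We set $\hbar=2m=1$ and consider the pair potential $V=g_0f$. The function $f$ is real, even and smooth, and satisfies

$$\tilde f(k)\ge0,\qquad \tilde f(0)=1,\qquad |\partial^\alpha f(x)|\le C_\alpha(1+|x|)^{-3-|\alpha|}\quad\text{for all }\alpha, \tag{1}$$

where the tilde denotes the Fourier transform. We do not require $f\ge 0$.

We fix $f$ and the chemical potential $\mu>0$, and let $g_0\to0^+$. The large parameter is the mean-field density $n=\mu/g_0$, and $v=nV=\mu f$ stays fixed. On the square torus $\mathbb T$ of side $L\ge n$, with $v$ periodized, the Hamiltonian is

$$H_N=-\sum_{i=1}^N\Delta_i+\mathcal V,\qquad \mathcal V=\frac1n\sum_{i<j}v(x_i-x_j).$$

Its ground state $\Psi$ is unique, smooth and positive. The ground-state energy $\mathcal E_N$ is therefore also the lowest energy without Bose symmetry. The pressure is

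$$P=\lim_{L\to\infty}P_L,\qquad P_L=L^{-2}\max_N(\mu N-\mathcal E_N),$$

and we call a maximizing $N$ *optimal*.

Throughout, $n$ is sufficiently large. The notation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $n,L,N$. The symbol $\ell$ stands for a bound $C(\ln L)^C$, which may change from line to line. Constants may depend on $f$, $\mu$, and the fixed orders and exponents chosen below.

We introduce the relative density, its fluctuation, and the spatial mean of the fluctuation,

$$\rho=\frac1n\sum_i\delta_{x_i},\qquad\phi=\rho-1,\qquad\bar\phi=\frac{N}{nL^2}-1.$$

In terms of the nonnegative form $(\eta,\zeta)_v=\iint\eta(x)v(x-y)\zeta(y)$, we have

$$\mathcal V-\mu N=\frac n2(\phi,\phi)_v-\frac{L^2}2\big[n\mu+v(0)(1+\bar\phi)\big]. \tag{2}$$

Since $(\phi,\phi)_v\ge\mu L^2\bar\phi^2$, comparison with a constant wavefunction shows that $0\le P_L\lesssim n$, and that $|\bar\phi|\lesssim n^{-1/2}$ for optimal $N$.

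Following Bogoliubov, Zubarev and Feenberg [10,11], we approximate the ground state by $e^{-nS[\phi]}$. Let $S'(x)$ and $S''(x,y)$ be the functional derivatives of $S$, and put $DS(x)=\nabla_x\cdot\nabla_yS''(x,y)|_{y=x}$. The chain rule gives the local energy

$$W:=e^{nS}(H_N-\mu N)e^{-nS}=n\mathcal W-\frac{L^2}2\big[n\mu+v(0)(1+\bar\phi)\big], \tag{3}$$

where

$$\mathcal W=\tfrac12(\phi,\phi)_v+\int(1+\phi)\Big(\Delta S'-|\nabla S'|^2+\frac1nDS\Big).$$

For $k\neq0$ define

$$E_k=\sqrt{k^4+2k^2\tilde v(k)},\qquad s_k=\frac{k^2}{E_k},\qquad \tilde u_k=\frac{\tilde v(k)}{E_k+k^2}, \tag{4}$$

and set all three to zero at $k=0$. For $k\ne0$ they obey $k^2(1+2\tilde u_k)=E_k$ and $k^2\tilde u_k(1+\tilde u_k)=\tilde v(k)/2$. Writing $S=\frac12\int\phi\,u*\phi+\Theta$, we obtain the exact identity

$$\begin{aligned}\mathcal W={}&L^2\Big[\frac\mu2\bar\phi^2+\frac{c_{1,0}}n(1+\bar\phi)\Big]+\mathcal L\Theta-\int\phi\,|\nabla u*\phi|^2\\&-2\int\phi\,(\nabla u*\phi)\cdot\nabla\Theta'-\int(1+\phi)|\nabla\Theta'|^2+\frac1n\int\phi\,D\Theta.\end{aligned} \tag{5}$$

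Here

$$c_{1,0}=\frac1{2L^2}\sum_k(E_k-k^2),\qquad \mathcal L\Theta=-\int\phi\,E\Theta'+\frac1n\int D\Theta,$$

and $E$ is the Fourier multiplier $E_k$.

To cancel the nonlinear terms of Eq. (5) we must invert $\mathcal L$, whose gap is of order $1/L$. However, these terms contain only gradients of $\Theta'$ and $\Theta''$, and for gradients the loss is logarithmic. Indeed, we show in Section 4.1 that the kernel $q_\tau$ of $e^{-\tau E}$ and the function $u$ satisfy

$$\|q_\tau\|_1\lesssim1,\qquad\int_0^\infty\|\nabla q_\tau\|_1\,d\tau\lesssim\ln L,\qquad\|\partial^\alpha\nabla u\|_1\lesssim\ln L. \tag{6}$$

We call a smooth translation-invariant kernel $K$ on $\mathbb T^m$ *tame* if $L^{-2}\int|\partial^\alpha K|\le\ell$ for every $\alpha$. For $m=0$ this means $|K|\le\ell L^2$. Tameness is preserved by three operations:

- integrating out one variable;
- multiplying two kernels that share exactly one variable, because the norms multiply by translation invariance;
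- setting two variables equal, because $W^{2,1}(\mathbb T)\subset L^\infty(\mathbb T)$ uniformly in $L\ge1$.

We write $K[\phi]=\int K\phi^{\otimes m}$ and assign the *weight* $m+2l$ to $n^{-l}K[\phi]$.

**Lemma 1.** *There are kernels $S_{l,m}$, with zero mean and tame first derivatives, and numbers $|c_{l,m}|\le\ell$, all independent of $n$ and $N$, with the following property. For every $J\ge3$, the choice*

$$\Theta=\sum_{m\ge2,\ 3\le m+2l\le J}n^{-l}S_{l,m}[\phi]$$

*gives*

$$\mathcal W=L^2\sum_{2\le m+2l\le J}c_{l,m}n^{-l}\bar\phi^{\,m}+\mathcal R, \tag{7}$$

*where $\mathcal R$ is a finite sum of terms of weight greater than $J$ with tame kernels.*

*Proof.* At weight two, Eq. (5) already has this form, with $c_{0,2}=\mu/2$. We proceed by increasing weight and, at fixed weight, by increasing $l$. The kernel of order $n^{-l}$ and degree $m$ in Eq. (5) is

$$-(E_{k_1}+\dots+E_{k_m})S_{l,m}+K_{l,m}.$$

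The source $K_{l,m}$ involves only $u$, kernels of smaller weight, and $S_{l-1,m+2}$. Each of them carries at least one derivative, and they are combined by the three operations above. Hence $K_{l,m}$ is tame.

Its mean value $\bar K_{l,m}$ contributes $L^2c_{l,m}\bar\phi^m$, where $c_{l,m}=L^{-2}\int K_{l,m}$. For $m\le1$ the kernel is constant and nothing else remains. For $m\ge2$ the rest is cancelled by

$$S_{l,m}=\int_0^\infty q_\tau^{\otimes m}*(K_{l,m}-\bar K_{l,m})\,d\tau.$$

To bound its derivatives, place one derivative on a factor $q_\tau$ and all the others on $K_{l,m}$, and use Eq. (6). ∎

### 2.2. Equation of state to all orders

Let $\sigma$ be the periodic kernel of $(1-\Delta)^{-3}$. It is positive, has integral one, and is $C^3$ with exponential decay. Its derivatives up to order five have bounded $L^1$ norms. We define the small-field region by

$$\|\phi\|=\sup_x|\sigma*\phi(x)|,\qquad t=n^{-1/80},\qquad\Omega=\{\|\phi\|\le t\}.$$

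Since $\phi=(1-\Delta)^3(\sigma*\phi)$, a tame kernel obeys $|K[\phi]|\le\ell L^2\|\phi\|^m$. The same argument, with $n^{-1}\le t^2$, gives on $\Omega$

$$|\partial^\alpha\nabla S'|\le\ell t,\qquad|\partial^\alpha\nabla\Theta'|\le\ell t^2. \tag{8}$$

By Eqs. (3) and (7), the local energy is almost constant on $\Omega$ at fixed $N$:

$$\big|W-nL^2F_L(\bar\phi,1/n)\big|\le\ell nL^2t^{J+1}, \tag{9}$$

where

$$F_L(x,\epsilon)=-\frac\mu2-\frac{\epsilon\, v(0)}2(1+x)+\sum_{2\le m+2l\le J}c_{l,m}\epsilon^lx^m. \tag{10}$$

Outside $\Omega$ the local energy is not controlled. The next two lemmas show that this region does not affect the ground-state energy, and the third removes the restriction on the volume. All three are proved in the Appendix. The exponents $a$ and $a'$ are arbitrary but fixed.

**Lemma 2.** *If $n\le L\le n^a$ and $N$ is optimal, the event $\|\phi\|>t/2$ has probability at most $\exp(-n^{1/5})$ in the exact ground state.*

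**Lemma 3.** *Let $n\le L\le n^a$, $|\bar\phi|\le n^{-1/3}$ and $T\le n^{a'}$. Start the diffusion*

$$dX_i=-2\nabla S'(X_i)\,d\tau+\sqrt2\,d\mathsf B_i \tag{11}$$

*from independent uniform positions, where the $\mathsf B_i$ are independent Brownian motions. With probability at least $1/2$ it stays in $\Omega$ up to time $T$.*

**Lemma 4.** *The limit $P$ exists, and $|P-P_L|\lesssim n\ln L/L$ for all $L\ge n$.*

For the lower bound on the energy we localize Barta's local-energy argument [19]. Let $N$ be optimal. Let $G$ be a piecewise linear function of $\|\phi\|$, equal to one below $t/2$ and to zero above $t$. Its gradient in the particle coordinates is bounded by a power of $n$. Factoring first $\Psi$ and then $e^{-nS}$ out of $G\Psi$ gives two expressions for its energy:

$$(\mathcal E_N-\mu N)\int G^2\Psi^2+\int\Psi^2|\nabla G|^2=\int WG^2\Psi^2+\int e^{-2nS}\big|\nabla(e^{nS}G\Psi)\big|^2.$$

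The last term is nonnegative, so Lemma 2 implies

$$\mathcal E_N-\mu N\ge\inf_\Omega W-1. \tag{12}$$

For the upper bound, take any $N$ with $|\bar\phi|\le n^{-1/3}$. The operator $e^{nS}(H_N-\mu N)e^{-nS}$ is $W$ minus the generator of Eq. (11). With normalized Lebesgue measure, the Feynman–Kac formula and Lemma 3 give

$$\tfrac12e^{-T\sup_\Omega W}\le\mathbb E\,e^{-\int_0^TW\,d\tau}=\big\langle e^{nS},e^{-T(H_N-\mu N)}e^{-nS}\big\rangle\le e^{2n\sup|S|-T(\mathcal E_N-\mu N)}.$$

The kernels of $S$ have zero mean and tame gradients, so Sobolev embedding bounds them by $\ell L$. The total variation of $\phi$ is $O(L^2)$. Thus $n\sup|S|$ is bounded by a power of $n$. Choosing $T$ to be a larger power gives

$$\mathcal E_N-\mu N\le\sup_\Omega W+1. \tag{13}$$

The allowed values of $\bar\phi$ have spacing $1/(nL^2)$. Equations (9), (12) and (13) therefore yield

$$\Big|P_L+n\min_{|x|\le n^{-1/3}}F_L(x,1/n)\Big|\lesssim\ell nt^{J+1}+L^{-2}. \tag{14}$$

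The polynomial $F_L$ is convex in $x$ on this interval, and $\partial_xF_L=\mu x+O(\ell|\epsilon|+\ell|x|^2)$. By Rouché's theorem it has an analytic critical point $x(\epsilon)=O(\ell\epsilon)$ on a complex disc $|\epsilon|\le1/\ell$. We may thus expand

$$-F_L(x(\epsilon),\epsilon)=\sum_jp_j(L)\epsilon^j.$$

Cauchy's estimates bound each coefficient by $\ell$, and the remainder after order $M$ by $\ell\epsilon^{M+1}$. Terms of Eq. (10) with $l+m>j$ do not affect $p_j(L)$, so this coefficient is independent of $J$ once $J\ge2j$.

Given $M$, choose $A=M+2$ and $J=80A$. Equation (14) and Lemma 4 give

$$P=\sum_{j=0}^Mp_j(L)\,n^{1-j}+O(\ell n^{-M})\qquad\text{for }n^A\le L\le n^{4A}. \tag{15}$$

The left side does not depend on $L$, and this forces the coefficients to converge. Take $L\le L'\le L^2$ and $n_0=L^{1/(2A)}$. Apply Eq. (15) to both $L$ and $L'$ at $n=n_0,2n_0,\dots,(M+1)n_0$. Subtracting and inverting a fixed Vandermonde matrix, we find

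$$|p_j(L)-p_j(L')|\le\ell\,L^{(j-1-M)/(2A)},\qquad j\le M.$$

Summing along $L,L^2,L^4,\dots$ shows that $p_j=\lim_{L\to\infty} p_j(L)$ exists and that the same bound holds for $|p_j(L)-p_j|$. We insert this in Eq. (15) with $L=n^{2A}$. Using the result with $M+1$ in place of $M$ absorbs the logarithms. We have proved our main result.

**Theorem.** *Let $f$ satisfy Eq. (1) and let $\mu>0$. There are finite numbers $p_j$, depending only on $f$ and $\mu$, such that for every $M\ge0$ the pressure in the thermodynamic limit satisfies*

$$\boxed{P(\mu,T=0)=\sum_{j=0}^Mp_j\Big(\frac{g_0}\mu\Big)^{j-1}+O(g_0^M),\qquad g_0\to0^+.} \tag{16}$$

The coefficient $p_j$ is the $j$-loop term, and it is determined by the finite recursion of Lemma 1. Although the Bogoliubov spectrum is gapless, no logarithm or fractional power of $g_0$ appears at any order.

### 2.3. Explicit coefficients for a finite-range interaction

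Minimizing Eq. (10) through second order gives $p_0=\mu/2$ and

$$p_1(L)=\frac{v(0)}2-c_{1,0},\qquad p_2(L)=\frac1{2\mu}\Big(c_{1,1}-\frac{v(0)}2\Big)^2-c_{2,0}. \tag{17}$$

Equations (5) and (7) are identities between polynomials with smooth kernels, so we may evaluate them on a Gaussian field. Write $\phi=\bar\phi+L^{-1}\sum_{k\ne0}\phi_ke^{ik\cdot x}$, with $\bar\phi$ fixed and $\langle\phi_k\phi_{-k}\rangle_G=s_k/n$. This average preserves weights. Since $E_ks_k=k^2$, Gaussian integration by parts gives $\langle\mathcal L\Theta\rangle_G=0$.

At weight three we find

$$c_{1,1}=c_{1,0}-\frac1{L^2}\sum_kk^2\tilde u_k^2s_k=\frac1{2L^2}\sum_k\tilde v(k)s_k. \tag{18}$$

At weight four we set $\bar\phi=0$, and only $\Theta_3=S_{0,3}[\phi]$ is needed. The following sums run over nonzero momenta with $k_1+k_2+k_3=0$, and an index $i$ stands for $k_i$. Define

$$B=\sum_{i<j}(k_i\cdot k_j)\,\tilde u_i\tilde u_j,\qquad E_{123}=E_1+E_2+E_3.$$

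Then $\int\phi|\nabla u*\phi|^2=-(3L)^{-1}\sum B\,\phi_1\phi_2\phi_3$, and the recursion gives

$$\Theta_3=\frac1{6L}\sum y\,\phi_1\phi_2\phi_3,\qquad y=\frac{2B}{E_{123}}.$$

Wick's theorem yields

$$\begin{aligned}n^2L^2\Big\langle-\int|\nabla\Theta_3'|^2\Big\rangle_G&=-\frac16\sum y^2s_1s_2s_3E_{123},\\ n^2L^2\Big\langle-2\int\phi\,(\nabla u*\phi)\cdot\nabla\Theta_3'\Big\rangle_G&=2\sum y\,(k_1\cdot k_2)\,\tilde u_2s_2s_3,\\ n^2L^2\Big\langle\frac1n\int\phi\,D\Theta_3\Big\rangle_G&=-\sum y\,(k_1\cdot k_2)\,s_3.\end{aligned}$$

Because $2\tilde u_2s_2-1=-s_2$, the last two lines add up to $-\sum y(k_1\cdot k_2)s_2s_3$. After symmetrization this equals $\frac16\sum y\,s_1s_2s_3E_{123}$. Hence

$$c_{2,0}=\frac1{3L^4}\sum s_1s_2s_3\Big(B-\frac{2B^2}{E_{123}}\Big). \tag{19}$$

We have $s_k\le1$, $s_k/E_k\lesssim1$ and $|k|\tilde u_k\lesssim\tilde v(k)$. The summands are therefore bounded, rapidly decreasing and continuous almost everywhere, so the Riemann sums converge. With $\int_k=\int d^2k/(2\pi)^2$, the equation of state is

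$$\boxed{\begin{aligned}P={}&\frac{\mu^2}{2g_0}-\frac12\int_k\big[E_k-k^2-\mu\tilde f(k)\big]+\frac{g_0}8\Big[\int_k\tilde f(k)(1-s_k)\Big]^2\\&+\frac{g_0}{3\mu}\int_{k_1}\!\int_{k_2}s_1s_2s_3\Big(\frac{2B^2}{E_{123}}-B\Big)+O(g_0^2).\end{aligned}} \tag{20}$$

The first two terms are the Gaussian pressure of Ref. [8], with the subtractions that the microscopic Hamiltonian supplies. The coefficient (19) is known from formal collective-variable perturbation theory [12]. In infinite volume it can be rearranged into Eq. (14) of Ref. [5], with the contact coupling replaced by $\tilde V(k)$. What is new in Eq. (20) is the proof that these terms give the exact pressure up to $O(g_0^2)$.

We now compare with the closed formula of Refs. [7,8], obtained for $\tilde V=g_0+g_2k^2$:

$$P=\frac{\mu^2}{16\pi\lambda^{3/2}}\Big[\ln\frac{\epsilon_0\lambda}\mu-\frac12\Big],\qquad\lambda=1+2\mu\frac{g_2}{g_0}, \tag{21}$$

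where $\epsilon_0$ is an energy cutoff. Our limit keeps $\lambda$ fixed. Let $f$ be an isotropic Schwartz function, and write $\tilde V=g_0w(k^2)=g_0+g_2k^2+g_4k^4+\dots$. The Mellin–Barnes representation of $\sqrt{1+x}-1-x/2$ gives

$$p_1=-\frac1{8\pi}\int_{\mathrm{Re}\,z=3/2}\frac{dz}{2\pi i}\,\frac{\Gamma(-z)\Gamma(z-\frac12)}{\Gamma(-\frac12)}(2\mu)^zZ(z),\qquad Z(z)=\int_0^\infty x^{1-z}w(x)^z\,dx.$$

Taylor expansion at $x=0$ continues $Z$ to the right, with polynomial growth on vertical lines. Near an integer $j\ge2$ one has $Z(z)=w_j/(j-z)+Z_j+O(z-j)$, where $w_j$ is the coefficient of $x^{j-2}$ in $w(x)^j$. Shifting the contour gives the asymptotic series, as $\mu\to0$,

$$p_1\sim\frac1{8\pi}\sum_{j\ge2}\binom{1/2}j(2\mu)^j\Big\{w_j\big[\ln2\mu+\psi(j-\tfrac12)-\psi(j+1)\big]-Z_j\Big\}, \tag{22}$$

where $\psi$ is the digamma function.

The part of $w_j$ that contains only $g_2$ is $\binom j2(g_2/g_0)^{j-2}$, and these parts sum to the prefactor in Eq. (21). The full coefficient of $\ln(1/\mu)$ is

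$$\frac{\mu^2}{16\pi}\Big[\lambda^{-3/2}+5\mu^2\frac{g_4}{g_0}+O(\mu^3)\Big].$$

Thus Eq. (21) has the correct one-loop logarithm through order $\mu^3$. It misses a shape correction at order $\mu^4$, as Beane anticipated [7]. The constants $Z_j$, which are fixed by the potential, replace the cutoff $\epsilon_0$.

The theorem also covers soft-core dipoles with any tilt angle $\vartheta$, an extension left open in Ref. [8]. An example is

$$\tilde f(k)=e^{-R^2k^2}\big[1+d\,|k|(\sin^2\vartheta\cos^2\varphi_k-\cos^2\vartheta)+d'k^2\big],\qquad d'\ge d^2/4,$$

where $\varphi_k$ is the polar angle of $k$. The bracket is nonnegative, and $f$ is a Gaussian smoothing of contact terms and of the dipolar $|x|^{-3}$ tail. Hence Eq. (1) holds, and Eqs. (16) and (20) apply.

## 3. Conclusions

We have shown that the loop expansion gives the zero-temperature pressure of a two-dimensional Bose fluid to every order in the coupling, in infinite volume and for any fixed ratio of the range to the healing length. This supplies the Gaussian equation of state with its next correction and with an error bound.

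The regime treated has many particles within the range of the potential. The theorem does not cover hard cores, potentials whose Fourier transform changes sign, or the limit $\mu\to0$ at fixed $g_0$. We do not claim that the series converges, and our estimates give no useful numerical value for the constants in the remainders.

## 4. Appendix

### 4.1. Proof of Eq. (6)

For $|\gamma|=|\beta|$, Eq. (1) gives $\partial^\gamma(x^\beta v)\in L^1(\mathbb R^2)$, so $|k|^{|\beta|}|\partial^\beta\tilde v|\lesssim1$. Also, $k^2+2\tilde v$ is comparable to $1+k^2$. Hence $E_k$ is comparable to $|k|+k^2$, and $|\partial^\beta E_k|\lesssim|k|^{-|\beta|}E_k$.

Put $\kappa=\min(\tau^{-1/2},\tau^{-1})$ and $e(p)=\tau E_{\kappa p}$. Uniformly in $\tau$,

$$\min(|p|,p^2)\lesssim e(p)\lesssim|p|+p^2,\qquad|\partial^\beta e|\lesssim|p|^{-|\beta|}e.$$

The second derivatives of $\exp(-e)$ are thus $O(1/|p|)$ near the origin and decay exponentially at infinity. It follows that $\exp(-e)$ and $p\exp(-e)$ are bounded in $W^{2,3/2}(\mathbb R^2)$.

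By the Hausdorff–Young inequality, their inverse Fourier transforms multiplied by $1+x^2$ are bounded in $L^3$. By Hölder's inequality the transforms themselves are bounded in $L^1$. Rescaling and periodizing gives $\|q_\tau\|_1\lesssim1$ and $\|\nabla q_\tau\|_1\lesssim\kappa$.

The times $\tau\le L$ therefore contribute $O(\ln L)$ to the integral in Eq. (6). For $\tau\ge L$ we use $\|\nabla q_\tau\|_1\le\sum_k|k|e^{-c\tau|k|}$, whose integral is $O(1)$.

The same bounds hold for the kernel $q^+_\tau$ of $e^{-\tau(E_k+k^2)}$. Since $\partial^\alpha\nabla u=\int_0^\infty\nabla q_\tau^+*\partial^\alpha v\,d\tau$, the last bound in Eq. (6) follows. ∎

### 4.2. Density fluctuations in the ground state: proof of Lemma 2

We tilt the ground state by an exponential of the local density and show that its mean density hardly changes. Step 2 is a many-body version of the Brezis–Oswald pairing [20], and Step 3 uses Bochner's identity in the manner of Bakry and Émery [21].

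Fix $x_0\in\mathbb T$ and $|\xi|\le n^{1/4}$. Put $\mathcal A=\frac\xi2\,\sigma*\phi(x_0)$, and let $\Phi$ be the normalized multiple of $e^{\mathcal A}\Psi$. In this subsection $\langle\cdot\rangle$ and the norms $\|\cdot\|_p$ of random variables refer to the probability density $\Phi^2$. We write

$${\sum}'=\frac1n\sum_i,\qquad b_i=\nabla_i\ln\Psi,\qquad\beta_i=\nabla_i\ln\Phi,\qquad\Xi=|\nabla\mathcal A|^2.$$

Then

$$|b_i-\beta_i|\lesssim n^{-3/4},\qquad\Xi\le n^{-1/2}\int|\nabla\sigma(\cdot-x_0)|^2\rho.$$

Optimality gives $\mathcal E_{N\pm1}\ge\mathcal E_N\pm\mu$. Removing particle $i$ therefore yields

$$H_N-\mathcal E_N\ge-\Delta_i+v*\phi(x_i)-v(0)/n.$$

For any smooth real $G$, the expectation of the left side in $G\Phi$ is $\langle|\nabla G+G\nabla\mathcal A|^2\rangle$. Hence

$$\big\langle|\nabla_iG+G\beta_i|^2+G^2[v*\phi(x_i)-v(0)/n]\big\rangle\le2\big\langle|\nabla G|^2+G^2\Xi\big\rangle. \tag{23}$$

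Adding a particle, with the trial function $\Phi\,h(x_{N+1})$, yields

$$-\Big\langle\int h^2\,v*\phi\Big\rangle\le\int|\nabla h|^2+\langle\Xi\rangle\int h^2. \tag{24}$$

We use cutoffs $h(x)=\chi((x-z)/r)$, with $r$ at least a large constant and at most $n^{1/4}$. The smooth function $0\le\chi\le1$ equals one on the unit disc and vanishes outside the disc of radius two.

Partition $\mathbb T$ into equal square cells $Q$ of side between one and two, and put $\omega_Q=(1+\mathrm{dist}(Q,z)/r)^{-3}$. The cells can be grouped into *blocks*, each contained in a disc of radius $r$, so that the sum over blocks of $\max\omega_Q$ is $O(1)$.

For a signed measure $\eta$,

$$\int h^2\eta\;v*\eta=(h\eta,h\eta)_v+\mathcal C[\eta],\qquad\mathcal C[\eta]=\frac12\iint[h(x)-h(y)]^2v(x-y)\eta(x)\eta(y).$$

By Eq. (1), $\sum_{Q'}\sup_{Q\times Q'}[h(x)-h(y)]^2|v(x-y)|\lesssim\omega_Q/r$. Consequently

$$|\mathcal C[\eta]|\lesssim r^{-1}\sum_Q\omega_Q\,|\eta|(Q)^2. \tag{25}$$

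**Step 1: bounded local moments.** Put $Y_z=1+(h\rho,h\rho)_v$ and $\Lambda=\sup_z\|Y_z\|_2$, which is finite because $N$ is finite.

Choose a Schwartz function $\theta\ge0$ that is positive on the closed disc of radius three and whose Fourier transform is supported where $\tilde v\ge\mu/2$. Then $|\tilde\theta|^2\lesssim\tilde v$, and so

$$\sum_{Q\subset\{h=1\}}\rho(Q)^2\lesssim\int\big(\theta*(h\rho)\big)^2\lesssim Y_z,$$

with constants independent of $r$. Applying this to each block gives

$$\|\mathcal C[\rho]\|_2\lesssim\Lambda/r,\qquad\|\rho(Q)\|_4\lesssim\Lambda^{1/2},\qquad\|\Xi\|_4\lesssim n^{-1/2}\Lambda^{1/2}.$$

The Cauchy–Schwarz inequality for $(\cdot,\cdot)_v$ bounds $v*(h\rho)$ and its gradient by $CY_z^{1/2}$. With $\nu=\rho(\mathrm{supp}\,h)$, this gives $|\nabla Y_z^{1/2}|^2\lesssim\nu/n$.

Now use $G=h(x_i)Y_z^{1/2}$ in Eq. (23), drop the first term, and apply $\sum'$. We obtain

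$$\langle Y_z^2\rangle\le\langle Y_z|\mathcal C[\rho]|\rangle+C\big\langle Y_z(1+\nu+\nu\Xi)+\nu^2\big\rangle\le\frac Cr\Lambda^2+C_r\big(\Lambda^{3/2}+n^{-1/2}\Lambda^2\big).$$

Take the supremum over $z$, fix $r$ to be a large constant, and then take $n$ large. This gives $\Lambda\lesssim1$, and hence

$$\|\rho(Q)\|_4\lesssim1,\qquad\|\Xi\|_4\lesssim n^{-1/2}. \tag{26}$$

This step requires no upper bound on $L$.

**Step 2: kinetic energy and coarse-grained density.** Let $r$ again be arbitrary in its allowed range. Use $G=h(x_i)$ in Eq. (23), apply $\sum'$, and add Eq. (24). By Eq. (26),

$$\frac12\Big\langle{\sum}'h(x_i)^2|\beta_i|^2\Big\rangle+\Big\langle\int h^2\phi\;v*\phi\Big\rangle\lesssim1+n^{-1/2}r^2\lesssim1.$$

Equations (25) and (26) give $\langle|\mathcal C[\phi]|\rangle\lesssim r$, so

$$\Big\langle{\sum}'h(x_i)^2|\beta_i|^2\Big\rangle+\big\langle(h\phi,h\phi)_v\big\rangle\lesssim r. \tag{27}$$

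Let $\zeta$ be the indicator of the disc of radius $3r$ about $z$. Then $(\zeta,\zeta)_v\lesssim r^2$, and $v*\zeta=\mu+O(1/r)$ on the support of $h$. The Cauchy–Schwarz inequality for $(h\phi,\zeta)_v$ gives $|\langle\int h\phi\rangle|\lesssim r^{3/2}$. The mean density $\varrho(x)=\langle\rho(x)\rangle$ therefore satisfies

$$\frac{\int h\varrho}{\int h}=1+O(r^{-1/2}). \tag{28}$$

**Step 3: a fourth-moment bound.** Set $r=n^{1/4}$ and define

$$\mathcal B=\Big\langle{\sum}'h^4|b_i|^4\Big\rangle,\qquad\mathcal D=\Big\langle{\sum}'h^4|\nabla b_i|^2\Big\rangle,\qquad\Pi=\Big\langle{\sum}'h^4\,b_i\cdot\nabla_i\mathcal V\Big\rangle.$$

Here $h=h(x_i)$, and $\nabla b_i$ contains the derivatives with respect to all particles.

Differentiating $\Delta\ln\Psi+|\nabla\ln\Psi|^2=\mathcal V-\mathcal E_N$ gives $\Psi^{-2}\,\mathrm{div}(\Psi^2\nabla b_i)=\nabla_i\mathcal V$. We multiply by $\Phi^2h^4b_i$ and integrate by parts:

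$$\mathcal D+\Pi\le\Big\langle{\sum}'\big(|\nabla h^4|+2h^4\Xi^{1/2}\big)|b_i||\nabla b_i|\Big\rangle.$$

Young's inequality and Eqs. (26) and (27) give

$$\tfrac12\mathcal D+\Pi\lesssim\Big\langle{\sum}'(r^{-2}h^2+h^4\Xi)|b_i|^2\Big\rangle\lesssim n^{-1/4}\big(1+\mathcal B^{1/2}\big). \tag{29}$$

To bound $\Pi$ from below, define for a smooth kernel $U(x,y)$

$$I[U]=-\frac1{n^2}\sum_{i\ne j}\big\langle\beta_i\cdot\nabla_yU(x_i,x_j)\big\rangle=\frac1{2n^2}\sum_{i\ne j}\big\langle\nabla_x\cdot\nabla_yU(x_i,x_j)\big\rangle.$$

The two forms agree by integration by parts. Replacing $b_i$ by $\beta_i$ gives

$$\Pi=I[h(x)^4v(x-y)]+O(n^{-3/4}r^2).$$

The second form of $I$ depends only on the symmetric part of the kernel, which here is $U_1+U_2$ with

$$U_1=h(x)^2v(x-y)h(y)^2,\qquad U_2=\tfrac12[h(x)^2-h(y)^2]^2v(x-y).$$

The kernel $\nabla_x\cdot\nabla_yU_1$ is positive semidefinite. Restoring the terms with $i=j$ thus gives $I[U_1]\ge-Cr^2/n$.

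For $U_2$ we use the first form of $I$. Equation (1) gives

$$\sum_{Q'}\sup_{Q\times Q'}|\nabla_yU_2|\lesssim\omega_Q\,r^{-2}\ln r.$$

Put $\kappa_Q=\langle\sum'_{x_i\in Q}|\beta_i|^2\rangle$. By Eq. (26),

$$\Big\langle\rho(Q')\,{\sum}'_{x_i\in Q}|\beta_i|\Big\rangle\le\kappa_Q^{1/2}\big\langle\rho(Q)\rho(Q')^2\big\rangle^{1/2}\lesssim\kappa_Q^{1/2}.$$

Each block has $O(r^2)$ cells and obeys $\sum_Q\kappa_Q\lesssim r$ by Eq. (27). On each block, therefore, $\sum_Q\kappa_Q^{1/2}\lesssim r^{3/2}$. It follows that $|I[U_2]|\lesssim r^{-1/2}\ln r$, and altogether

$$\Pi\ge-Cn^{-1/8}\ln n. \tag{30}$$

Finally, integration by parts gives $2\langle h^4|b_i|^2b_i\cdot\beta_i\rangle=-\langle\mathrm{div}_i(h^4|b_i|^2b_i)\rangle$. By Hölder's inequality,

$$\mathcal B\lesssim r^{-1/2}\mathcal B^{3/4}+(\mathcal B\mathcal D)^{1/2},$$

so $\mathcal B\lesssim r^{-2}+\mathcal D$. Combining this with Eqs. (29) and (30) gives $\mathcal B\lesssim n^{-1/9}$. The same bound holds with $\beta_i$ in place of $b_i$.

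**Step 4: concentration.** We have $\nabla\varrho(x)=2\langle\sum'\delta(x-x_i)\beta_i\rangle$. Hölder's inequality and Step 3 give

$$\int_{|x-z|\le n^{1/4}}|\nabla\varrho^{1/4}|^4\lesssim n^{-1/9}.$$

By Morrey's inequality, $\varrho^{1/4}$ varies by $O(n^{-1/72})$ on the disc of radius $2n^{1/36}$ about $z$. Equation (28) with $r=n^{1/36}$ shows that $\varrho=1+O(n^{-1/72})$ at some point of that disc. Since $z$ is arbitrary, $\sup|\varrho-1|\lesssim n^{-1/72}$. Therefore

$$\Big|\frac d{d\xi}\ln\int\Psi^2e^{\xi\,\sigma*\phi(x_0)}\Big|=\big|\sigma*(\varrho-1)(x_0)\big|\lesssim n^{-1/72}\qquad\text{for }|\xi|\le n^{1/4}.$$

Markov's inequality at $\xi=\pm n^{1/4}$ bounds the ground-state probability of $|\sigma*\phi(x_0)|>t/4$ by $2\exp(-n^{1/4}t/8)$.

For every configuration, $\sigma*\phi$ has Lipschitz constant $O(L^2)$. We take a union bound over a grid of spacing $1/(nL^2)$, which has polynomially many points. Since $n^{1/4}t=n^{19/80}$, the lemma follows. ∎

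### 4.3. Stability of the diffusion: proof of Lemma 3

Let $\tau_*$ be the first time at which $\|\phi_\tau\|\ge t$. Choose grids of spacing at most $1/(nL^2)$ in $\mathbb T$ and in $[0,T]$, the latter containing $T$. For a grid point $(x,T')$ put $\eta_\tau=\sigma*q_{T'-\tau}(\cdot-x)$.

We apply Itô's formula to the empirical density, as in Ref. [22]. The linear part of the drift of $\int\eta_\tau\phi_\tau$ is $-\int\phi_\tau E\eta_\tau$, because $k^2(1+2\tilde u_k)=E_k$. It cancels the time derivative of $\eta_\tau$, leaving

$$d\int\eta_\tau\phi_\tau=-2\Big[\int\phi_\tau\nabla\eta_\tau\cdot\nabla S'+\int\nabla\eta_\tau\cdot\nabla\Theta'\Big]d\tau+\frac{\sqrt2}n\sum_i\nabla\eta_\tau(X_i)\cdot d\mathsf B_i.$$

We estimate the initial value, the drift and the martingale up to time $\min(\tau_*,T')$.

*Initial value.* The variable $\sigma*\phi_0(x)$ has mean $\bar\phi$ and variance $O(1/n)$, and its independent summands are $O(1/n)$. Bernstein's inequality and the spatial grid give $\|\phi_0\|\lesssim n^{-1/3}$ with probability tending to one. By Eq. (6), $|\int\eta_0\phi_0|\lesssim n^{-1/3}$ on that event.

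*Drift.* The first integral is at most $\|\phi_\tau\|\,\|(1-\Delta)^3(\nabla\eta_\tau\cdot\nabla S')\|_1$. In Leibniz's rule, one term contains $(1-\Delta)^3\nabla\eta_\tau$, which is a translate of $\nabla q_{T'-\tau}$. The other terms place at most five derivatives on $\sigma$. By Eq. (8), the whole drift is bounded by $\ell t^2\|\nabla q_{T'-\tau}\|_1$. By Eq. (6), its time integral is at most $\ell t^2$.

*Martingale.* Before $\tau_*$ we have $\sigma*\rho\le2$, so

$$\int|\nabla\eta_\tau|^2\rho\le2\|\nabla\eta_\tau\|_\infty\|\nabla q_{T'-\tau}\|_1\lesssim\|\nabla q_{T'-\tau}\|_1.$$

The quadratic variation is thus $O(n^{-1}\ln L)$. By the exponential martingale inequality, the stopped martingale ever exceeds $n^{-1/3}$ in modulus with probability at most $2\exp(-cn^{1/3}/\ln L)$.

There are polynomially many grid points, so all these bounds hold simultaneously with probability tending to one. Suppose that $\tau_*\le T$ on this event, and let $T'$ be the first grid time not smaller than $\tau_*$. The Fourier series gives $\|\sigma*q_\tau-\sigma\|_\infty\lesssim\tau$, so the errors due to the grids are $O(1/n)$. We obtain

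$$t\le\|\phi_{\tau_*}\|\lesssim n^{-1/3}+\ell t^2,$$

which is false for large $n$. ∎

### 4.4. The thermodynamic limit: proof of Lemma 4

Let $n\le L\le L'$, and take an optimal ground state on a torus of side $L_1\in\{L,L'\}$. It is translation invariant. Choose a square of side $L$ and a smooth function $0\le\chi\le1$ supported inside it, with bounded gradient and equal to one outside a boundary layer of unit width.

Geometric localization [23] gives a Fock-space state supported in this square. Its one- and two-particle density matrices are $\chi\gamma_1\chi$ and $\chi^{\otimes2}\gamma_2\chi^{\otimes2}$, where $\gamma_1$ and $\gamma_2$ are those of the ground state.

Compared with the fraction $L^2/L_1^2$ of the original state, the kinetic energy increases by at most $CnL$, and the particle number changes by $O(nL)$. The interaction energy changes only through pairs that touch the boundary layer, leave the square, or interact through a periodic image. By Eq. (26) with $\xi=0$ and the decay in Eq. (1), these pairs contribute at most

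$$Cn\sum_Q\big(1+\mathrm{dist}(Q,\text{boundary})\big)^{-1}\lesssim nL\ln L,$$

where the sum runs over the cells meeting the square. In any torus of side at least $L$, the localized state therefore has grand canonical energy at most $-L^2P_{L_1}+CnL\ln L$.

Taking $L_1=L'$ and placing the state in the torus of side $L$ gives

$$P_L\ge P_{L'}-Cn\frac{\ln L}L.$$

Next take $L_1=L$ and place $\lfloor L'/L\rfloor^2$ independent copies in disjoint squares of the torus of side $L'$. Their mutual interaction is again $O(nL\ln L)$ per copy. Since $P_L\lesssim n$, we get

$$P_{L'}\ge P_L-Cn\Big(\frac{\ln L}L+\frac L{L'}\Big).$$

Letting $L'\to\infty$, the upper and lower limits of $P_{L'}$ both lie within $Cn\ln L/L$ of $P_L$. As $L$ is arbitrary, they coincide. ∎
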